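\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,paralist,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\myparagraph}[1]{\medskip\noindent{\bf #1}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\COST}{\mathsf{C}}
\newcommand{\cost}{\mathsf{c}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\wind}{\mathrm{wind}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\title{The Approximation Threshold of the Joint Replenishment Problem\\ Lies Between $7/5$ and $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Joint Replenishment Problem (JRP), a supplier serves the orders of several retailers through a common warehouse. A shipment costs $\COST$, plus $\cost_\rho$ for each retailer $\rho$ that it reaches, and every order accrues a waiting cost until it is served. The goal is a schedule of minimum total cost.

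For arbitrary waiting costs, the best published approximation ratio is $1.791$. For JRP-D, where waiting costs are replaced by deadlines, it is $1.574$. Both problems are known to be APX-hard.

We narrow the gap from both sides. For every $\eps>0$ we give a randomized $(3/2+\eps)$-approximation algorithm for JRP with arbitrary waiting costs. We also show, by a reduction from Unique Games, that even JRP-D is hard to approximate within any factor smaller than $7/5$.
\end{abstract}

\section{Introduction}

In the Joint Replenishment Problem (JRP), retailers issue orders over time, and a supplier serves them by shipments routed through a warehouse. A shipment costs $\COST$, and each retailer $\rho$ that joins it pays a further $\cost_\rho$ to have all its outstanding orders served. An order served at time $t$ incurs a waiting cost $h(t)$, where $h$ is a non-decreasing function specific to that order. We wish to minimize the sum of all these costs. In the special case called JRP-D, each order has a \emph{period} during which it must be served, and waiting within that period is free.

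JRP is strongly NP-hard~\cite{arkin}, and already JRP-D is APX-hard~\cite{nonner,deadlines}. Levi, Roundy and Shmoys~\cite{lrs} gave a primal-dual $2$-approximation, and Levi et al.~\cite{lrss} reached $1.8$ by rounding the natural linear program. For JRP-D, Nonner and Souza~\cite{nonner} obtained ratio $5/3$, and Bienkowski et al.~\cite{deadlines} obtained $1.574$ together with a lower bound of $1.245$ on the integrality gap. Bienkowski, Byrka, Chrobak, Je\.z and Sgall~\cite{source} combined the algorithms of \cite{lrss} and \cite{deadlines} into a $1.791$-approximation for general JRP. To our knowledge this is still the best published ratio; see~\cite{dentes} for a recent account.

\myparagraph{Our contributions.}
We give a $(3/2+\eps)$-approximation algorithm for JRP with arbitrary waiting costs (Theorem~\ref{thm:upper}). It solves a linear program that describes distributions over local schedules, cuts the time line into blocks, and opens one or two randomly drawn local schedules in each block. The main work is to show that every retailer can join these independent pieces so that its shipping cost and the waiting cost of each of its orders grow by a factor of at most $3/2$.

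We then show that JRP-D, and hence JRP, is NP-hard to approximate within $7/5-\eps$ under the Unique Games Conjecture~\cite{khot} (Theorem~\ref{thm:lower}). A proof of that conjecture is given in the recent preprint~\cite{ugc}, and with it the NP-hardness is unconditional. The two bounds do not meet, and we leave the exact threshold open.

\section{Preliminaries}\label{sec:prelim}

We write $z^+=\max\{z,0\}$. It suffices to ship at arrival times of orders, which we number $T=\{1,\dots,n\}$. An \emph{interval} is a set of consecutive elements of $T$. A schedule consists of a set $W\subseteq T$ of shipment times and, for each retailer $\rho$, a set $S_\rho\subseteq W$ of \emph{deliveries}.

Consider an order of $\rho$ that arrives at time $a$, and put $h(n+1)=\infty$. Its waiting cost is $h(a)$ plus the sum of $h(d+1)-h(d)$ over all $d\in[a,n]$ with $S_\rho\cap[a,d]=\emptyset$, where $\infty-\infty=0$. Every schedule pays the non-negative constant $h(a)$, so we may drop it. Collecting terms, we obtain \emph{penalties} $p_{\rho,I}\in[0,\infty]$, indexed by intervals $I$, such that a schedule costs
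\begin{equation}\label{eq:cost}
 \COST\,|W|+\sum_\rho\Big(\cost_\rho|S_\rho|+\sum_{I:\,I\cap S_\rho=\emptyset}p_{\rho,I}\Big).
\end{equation}
Given $W$, the best $S_\rho\subseteq W$ is found by a shortest-path computation. We assume that the optimum is finite. The ratio of a randomized algorithm refers to its expected cost.

\section{An Upper Bound of \texorpdfstring{$3/2+\eps$}{3/2+eps} for JRP}

Fix an integer $k\ge2$, and let $\eta=1/k$ and $K=k^2$. We show ratio $3/2+6\eta$.

\myparagraph{Linear program.}
Variable $x_t$ indicates a shipment at time $t$, and $y_{\rho,I}$ indicates that $\rho$ has a delivery in the interval $I$. Write $x(J)=\sum_{t\in J}x_t$ and $\mu_\rho(J)=\sum_{t\in J}y_{\rho,\{t\}}$.

As in lift-and-project relaxations~\cite{sa}, we add local distributions, one for every interval $J$. For $S\subseteq W\subseteq J$ with $|W|\le K$, variable $\lambda_J(W)$ indicates that the set of shipments in $J$ is $W$, and $\lambda_{J,\rho}(W,S)$ indicates that, in addition, the set of deliveries to $\rho$ in $J$ is $S$. Variable $\lambda^*_J$ indicates that $J$ has more than $K$ shipments, and $\nu_{J,\rho}$ indicates that, in addition, $\rho$ has a delivery in $J$. All variables lie in $[0,1]$. We minimize
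\[
 \COST\,x(T)+\sum_\rho\Big(\cost_\rho\,\mu_\rho(T)+\sum_I p_{\rho,I}\,(1-y_{\rho,I})\Big)
\]
subject to the following constraints, for all $\rho$ and $J$:
\begin{align}
 &y_{\rho,I\cup I'}\le y_{\rho,I}+y_{\rho,I'}\quad\text{for all adjacent intervals } I,I', \label{lp:sub}\\
 &\textstyle\lambda^*_J+\sum_W\lambda_J(W)=1,\qquad K\lambda^*_J+\sum_W|W|\,\lambda_J(W)\le x(J), \label{lp:ware}\\
 &\textstyle\nu_{J,\rho}\le\lambda^*_J,\qquad \sum_S\lambda_{J,\rho}(W,S)=\lambda_J(W)\quad\text{for all } W, \label{lp:marg}\\
 &\textstyle\nu_{J,\rho}+\sum_{W,S}|S|\,\lambda_{J,\rho}(W,S)\le\mu_\rho(J), \label{lp:count}\\
 &\textstyle\nu_{J,\rho}+\sum_{W,S:\,S\cap I\ne\emptyset}\lambda_{J,\rho}(W,S)\ge y_{\rho,I}\quad\text{for all intervals } I\subseteq J. \label{lp:hit}
\end{align}
A term with $p_{\rho,I}=\infty$ is replaced by the constraint $y_{\rho,I}=1$. The indicators of any schedule of finite cost satisfy all constraints, so this is a relaxation of JRP. It has $n^{O(K)}$ variables and constraints per retailer.

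\myparagraph{The algorithm.}
\begin{compactenum}
\item Compute an optimal solution of the linear program.
\item Scan $T$ from left to right, starting from a fictitious gate at time $0$. Declare $t$ a \emph{gate} if $x([b+1,t])>k$, where $b$ is the previous gate. Add a fictitious gate at time $n+1$. The (possibly empty) sets of times strictly between consecutive gates are the \emph{blocks}.
\item Independently for each non-empty block $J$, toss a fair coin, and accordingly draw one or two independent sets from the distribution $\lambda_J(\cdot)/(1-\lambda^*_J)$.
\item Ship at all gates in $T$ and at all times in the drawn sets. Give each retailer its best subset of these shipments.
\end{compactenum}
\smallskip
There are at most $\eta\,x(T)$ gates in $T$. Every block has $x(J)\le k$, so $\lambda^*_J\le\eta$ by \eqref{lp:ware}. By \eqref{lp:ware} again, the expected number of shipments is at most
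\begin{equation}\label{eq:ware}
 \Big(\eta+\frac{3}{2(1-\eta)}\Big)x(T)\le\Big(\frac32+4\eta\Big)x(T).
\end{equation}
From now on we fix a retailer $\rho$ and omit it from the notation.

\myparagraph{Cells.}
The blocks and the singletons $\{b\}$, for gates $b\in T$, are called \emph{cells}. With each cell $J$ we associate a random set $S_J\subseteq J$. For a non-empty block, $S_J$ is the second component of a pair drawn from $\lambda_{J,\rho}(\cdot,\cdot)/(1-\lambda^*_J)$. For an empty block, $S_J=\emptyset$ and $\nu_J=0$. For a gate $b$ preceded by block $J^-$ and followed by block $J^+$, the set $S_{\{b\}}$ equals $\{b\}$ with probability
\[
 z_b=\min\big\{1,\;y_{\{b\}}+\nu_{J^-}+\eta\,\mu(J^-\cup\{b\}\cup J^+)\big\},
\]
and is empty otherwise. Let $\cov(I)=\sum_J\Pr[S_J\cap I\neq\emptyset]$, where the sum is over all cells.

\begin{lemma}\label{lem:cells}
We have $\sum_J\E|S_J|\le(1+4\eta)\mu(T)$, and $1-\cov(I)\le(1+2\eta)(1-y_I)$ for every interval $I$.
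\end{lemma}

\begin{proof}
By \eqref{lp:count}, each block has $\E|S_J|+\nu_J\le\mu(J)/(1-\eta)\le(1+2\eta)\mu(J)$. The last terms in the definitions of the $z_b$ sum to at most $2\eta\,\mu(T)$. This gives the first claim.

If $I$ lies inside a block $J$, then \eqref{lp:marg} and \eqref{lp:hit} give
\[
 1-\cov(I)\le\frac{1-\lambda^*_J-y_I+\nu_J}{1-\lambda^*_J}\le\frac{1-y_I}{1-\eta}\le(1+2\eta)(1-y_I).
\]
Otherwise $I$ contains a gate. We may assume that $z_b<1$ for all gates $b\in I$, as otherwise $\cov(I)\ge1$. By \eqref{lp:sub} and \eqref{lp:hit},
\[
 y_I\le\sum_{b}y_{\{b\}}+\sum_J\big(\Pr[S_J\cap I\ne\emptyset]+\nu_J\big),
\]
where $b$ ranges over the gates in $I$ and $J$ over the blocks that meet $I$. Each of these blocks is adjacent to a gate in $I$, and all but at most one are immediately followed by a gate in $I$. Since $\nu_J\le\eta$ and $\mu(I)\ge y_I$, we get $\cov(I)\ge y_I-\eta+\eta\,y_I$, that is, $1-\cov(I)\le(1+\eta)(1-y_I)$.
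\end{proof}

The approximation ratio will follow from the next lemma, whose proof takes most of this section.

\begin{lemma}\label{lem:round}
Independently for each cell $J$, draw one or two independent copies of $S_J$, according to a fair coin. There is a random set $S\subseteq T$, consisting of gates and of elements of the drawn sets, such that
\[
 \E|S|\le\tfrac32\sum_J\E|S_J|\qquad\text{and}\qquad
 \Pr[S\cap I=\emptyset]\le\tfrac32\,(1-\cov(I))^+\quad\text{for every interval } I.
\]
\end{lemma}

\myparagraph{High-level idea.}
As in \cite{lrss,source}, we use a virtual time that measures the retailer's fractional deliveries. Each cell becomes a segment of length at most $1$. Its endpoints are gates, and each non-empty drawn set becomes a point inside it. The retailer hops along these points, advancing by at most $1$ in each hop. The amount by which a hop falls short of $1$ is its \emph{waste}, a notion that comes from the tally game of \cite{nonner,deadlines}.

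With deadlines only, the retailer should always hop as far as possible. With waiting costs this can fail, because the route may lock onto the gates and always miss an interval of virtual length just below $1$. We therefore control the \emph{distribution} of the retailer's position through three invariants, and add a limited number of stops to maintain them. All of this is used only in the analysis.

\myparagraph{Crossing one cell.}
Draw one or two independent uniform \emph{labels} $u_i\in[0,1)$, according to a fair coin. For a number $a$ independent of the labels, its \emph{lag} is $w=\min_i\,((a-u_i)\bmod1)$. The lag is independent of everything determined before the labels are drawn. For $z\in[0,1]$, its tail, density and truncated mean are
\[
 q(z)=\Pr[w>z]=(1-z)\big(1-\tfrac z2\big),\quad f(z)=\tfrac32-z,\quad
 \omega(z)=\E\min\{w,z\}=z-\tfrac34z^2+\tfrac16z^3 .
\]
We set $q(z)=0$ for $z>1$. Note that $\E w=\omega(1)=\frac5{12}$, that $\omega(\frac12)=\frac13$, and that
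\begin{equation}\label{eq:square}
 \tfrac32(\ell-\omega(\ell))=\tfrac98\ell^2-\tfrac14\ell^3\ge\ell^2\qquad\text{for }\ell\in[0,\tfrac12].
\end{equation}
Call a random variable $r\in(0,1]$ \emph{admissible} if
\begin{compactenum}
\item[(A1)] $\Pr[r\le s]\le\frac32s$ for all $s\ge0$,
\item[(A2)] $\Pr[r>1-\ell]\ge\ell^2$ for all $\ell\in[0,\frac12]$, and
\item[(A3)] $\E r\ge\frac7{16}$.
\end{compactenum}
A variable in $(0,1]$ that stochastically dominates an admissible one is admissible. In the next lemma the cell is $[0,m]$, its left gate is at position $0$, and $r$ is the farthest position that the retailer can reach with its next hop.

\begin{lemma}\label{lem:core}
Let $m\in[0,1]$, and let $r$ be admissible and independent of the labels. There is a randomized rule that makes none, one or both of two possible \emph{stops}: a stop at the left gate, and a \emph{visit} to one drawn label $u<m$. Put
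\[
 r'=\begin{cases}1-m+u&\text{if it visits } u,\\ 1-m&\text{if it stops only at the gate,}\\ r-m&\text{if it makes no stop.}\end{cases}
\]
The rule has the following properties.
\begin{compactenum}[\rm(a)]
\item If it visits $u$ without stopping at the gate, then $u\le r$.
\item The visited label has a (sub-probability) density bounded by $\frac32$.
\item The expected number of stops is at most $\frac32m$.
\item The variable $r'$ is admissible.
\end{compactenum}
\end{lemma}

\begin{proof}
For $m=0$ we make no stop, so let $m>0$. Put $H(s)=\Pr[r\le s]$ and $r(v)=\min\{s:H(s)\ge v\}$. Using extra randomness, write $r=r(V)$, where $V$ is uniform in $(0,1)$ and independent of the labels. Then $r\le s$ if and only if $V\le H(s)$. Conditions (A1) and (A2) give
\begin{equation}\label{eq:quant}
 r(v)\ge\tfrac23v\quad\text{for all } v,\qquad r(v)\ge1-\sqrt{1-v}\quad\text{for } v\ge\tfrac34 .
\end{equation}
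Given (b), condition (A1) for $r'$ follows from the two bounds
\begin{equation}\label{eq:A1}
 \Pr[r'\le s]\le\tfrac32s\quad\text{for } 0\le s<1-m,\qquad \Pr[\text{visit}]\ge\tfrac32m-\tfrac12 .
\end{equation}
Indeed, for $s\ge1-m$ we then have $\Pr[r'\le s]\le\frac32(1-m)+\frac32(s-1+m)$.

\medskip\noindent\emph{Short cells: $m\le\frac12$.}
Let $\xi=\frac32m\le\frac34$. If $V>\xi$, make no stop; in this case $r>m$ by \eqref{eq:quant}. If $V\le\xi$, let $w$ be the lag of $a=\min\{r,m\}$. Visit the label $a-w$ if $w\le a$, and stop at the gate otherwise. Properties (a)--(c) are immediate. When $V\le\xi$ we have $a\ge\frac23V$, so for $\ell\le m$,
\begin{equation}\label{eq:late}
 \Pr[\text{visit with } u>m-\ell]\ge\tfrac32\int_0^\ell(1-q(z))\dd z=\tfrac32(\ell-\omega(\ell)).
\end{equation}

For $s<1-m$ we have $\Pr[r'\le s]=(H(m+s)-\xi)^+\le\frac32s$. The second bound in \eqref{eq:A1} follows from \eqref{eq:late} with $\ell=m$, because $\omega(m)\le\frac13$. This proves (A1).

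For $\ell\le m$, (A2) follows from \eqref{eq:late} and \eqref{eq:square}. For $m<\ell\le\frac12$,
\[
 \Pr[r'>1-\ell]=\xi+\min\{1-\xi,\,\Pr[r>1-(\ell-m)]\}\ge\xi+(\ell-m)^2\ge\ell^2 .
\]

For (A3), integrating \eqref{eq:late} over $\ell$ gives $\E[u;\text{visit}]\ge m^3/3$. Since $\xi-m=\xi/3$,
\[
 \E r'\ge\int_\xi^1r(v)\dd v+\frac\xi3+\frac{m^3}3 .
\]
If $r(\xi)\le\frac13$, the integral is at least $\E r-\xi/3$, and we are done. Otherwise $r(v)\ge r_0(v)$ for $v\ge\xi$, where $r_0(v)$ equals $\frac13$ on $[0,\frac12]$, $\frac23v$ on $[\frac12,\frac34]$, and $1-\sqrt{1-v}$ on $[\frac34,1]$. Now
\[
 \int_0^1r_0=\frac16+\frac5{48}+\frac16=\frac7{16},\qquad
 \int_0^\xi r_0=\frac\xi3+\frac13\Big(\big(\xi-\tfrac12\big)^+\Big)^2 .
\]
If $\xi>\frac12$ then $m>\frac13$, and so $(\xi-\frac12)^2\le(m/2)^2\le m^3$. Hence $\E r'\ge\frac7{16}$.

\medskip\noindent\emph{Long cells: $m>\frac12$.}
Let $w$ be the lag of $r$, and let $X=r-w$. We define tentative stops, each with a \emph{rank}.
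\begin{compactitem}
\item If $X<m$, there is a \emph{first stop}, of rank $V$. It is the visit to label $X$ if $X\ge0$, and the stop at the gate if $X<0$.
\item If $X+1<m$, there is also a \emph{second stop}, of rank $1+V$. It is the visit to label $X+1$.
\end{compactitem}
The expected number of tentative stops of rank at most $v$ is continuous in $v$ and is at most $v$. If the expected number of all tentative stops is at most $\frac32m$, we make all of them. Otherwise we \emph{truncate}: we make those of rank at most $v^*$, where $v^*\ge\frac32m$ is chosen so that their expected number is exactly $\frac32m$. Properties (a) and (c) are clear, and (b) holds because the visited label is $X\bmod1$. If no stop is made, then $X\ge m$ or $V>\frac32m$, so $r'>0$ almost surely.

Suppose first that we do not truncate. Then $r'\ge Y:=(a-w)\bmod1$, where $a=(r-m)\bmod1$. Given $r$, the density of $Y$ is a rearrangement of $f$. Thus $Y$ satisfies (A1), and $\Pr[Y>1-\ell]\ge q(1-\ell)\ge\ell^2$. Moreover,
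\[
 \E[Y\mid r]=a-\tfrac5{12}+q(a)=\tfrac7{12}-\tfrac12a(1-a)\ge\tfrac{11}{24}>\tfrac7{16}.
\]
So $r'$ is admissible. In the rest of the proof we assume that we truncate.

\smallskip\noindent\emph{Condition (A1).}
Let $s<1-m$. The event $r'\le s$ means that $V\le H(m+s)$ and no stop is made. If $H(m+s)\le v^*$, this requires $X\ge m$, hence $w\le s$, which has probability at most $\frac32s$. If $H(m+s)>v^*$, then only first stops are made, and only when $V\le H(m+s)$. The event then has probability $H(m+s)-\frac32m\le\frac32s$.

The probability of stopping at the gate is at most $\E q(r)$. We have
\[
 q(r)+\tfrac34r=\tfrac34+\tfrac14(1-r)(1-2r)\le\tfrac34+\tfrac14(1-r)(1-2r)^+ .
\]
The last term is non-increasing in $r$, so by (A1) its expectation is at most $\frac38\int_0^{1/2}(1-s)(1-2s)\dd s=\frac5{64}$. By (A3), $\E q(r)\le\frac34+\frac5{64}-\frac{21}{64}=\frac12$. Since the expected number of stops is $\frac32m$, the second bound in \eqref{eq:A1} follows.

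\smallskip\noindent\emph{Condition (A2).}
Let $G(z)=\min\{v^*,H(z)+H(z-1)\}$. For $t\in[0,m]$, the expected number of stops made at positions at most $t$ is $\E G(t+w)$. In particular, $\E G(m+w)=\frac32m$. Take $t=m-\ell$ with $\ell\le\frac12$. If $w\le\ell$, then $G(t+w)\le\frac32(t+w)$. The product form of $q$ gives $q(\ell+z)\le q(\ell)q(z)$, so, conditioned on $w>\ell$, the variable $w-\ell$ is stochastically dominated by an unconditioned lag. As $G$ is non-decreasing, $\E[G(t+w)\mid w>\ell]\le\frac32m$. Together,
\[
 \E G(t+w)\le\tfrac32\,\E\min\{t+w,m\}=\tfrac32(t+\omega(\ell)).
\]
So a label larger than $t$ is visited with probability at least $\frac32(\ell-\omega(\ell))\ge\ell^2$.

\smallskip\noindent\emph{Condition (A3).}
Define the waste of a first stop as $\min\{w,r\}$, and that of a second stop as $w-r$. Then $r'=r-m+\sum(1-\text{waste})$, where the sum is over the stops made. Their expected number is $\frac32m$, so
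\[
 \E r'=\E r-\Delta,\qquad\text{where}\quad\Delta=\E\sum\big(\text{waste}-\tfrac13\big).
\]
Let $\Gamma(z)=\int_0^{z^+}(\frac13-s)^+f(s)\dd s$ and $\Lambda(z)=\E(w-z-\frac13)^+$. Condition on $V$. If $V\le v^*$, the first stop is made unless $w\le r-m$, so it contributes at most $\omega(r)-\frac13+\Gamma(r-m)$ to $\Delta$. The second stop contributes at most $\Lambda(r)$. In Appendix~\ref{app} we verify that, for every number $r\in[0,1]$,
\begin{align}
 \omega(r)-\tfrac13+\Gamma(r-\tfrac12)&\le\tfrac12\big(r-\tfrac7{16}\big),\label{eq:E1}\\
 \omega(r)-\tfrac13+\Gamma(r-\tfrac58)+\Lambda(r)&\le\tfrac38\big(r-\tfrac7{16}\big),\label{eq:E2}\\
 1-m+r-\omega(r)-\textstyle\int_0^{(r-m)^+}(1-s)f(s)\dd s&\ge\tfrac{35}{96}+\tfrac r6\qquad\text{if } m\in[\tfrac12,\tfrac58].\label{eq:E3}
\end{align}
If $v^*\le1$, no second stop is made. By \eqref{eq:E1} and the monotonicity of $\Gamma$ and $r(\cdot)$, we get $\Delta\le\frac12\int_0^{v^*}(r(v)-\frac7{16})\dd v\le\frac{v^*}2(\E r-\frac7{16})$. If $v^*>1$ and $m\ge\frac58$, then $\Delta\le\frac38(\E r-\frac7{16})$ by \eqref{eq:E2}. In both cases $\E r'\ge\frac7{16}$.

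Finally, let $v^*>1$ and $m<\frac58$. All tentative first stops are made, and second stops only increase $r'$. Thus $r'\ge1-m+X^+$ if $X<m$, and $r'=1-m+X-(1-w)$ if $X\ge m$. As $\E[X^+\mid r]=r-\omega(r)$, the left side of \eqref{eq:E3} is a lower bound on $\E[r'\mid r]$. Hence $\E r'\ge\frac{35}{96}+\frac7{96}=\frac7{16}$.
\end{proof}

\myparagraph{Joining the cells.}
We now apply Lemma~\ref{lem:core} to consecutive cells. One complication remains: a drawn set may contain several deliveries, so it is entered and left at different virtual times.

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Number the cells $1,\dots,N$ from left to right, and let $S_j$ be the random set of cell $j$. Let $g_{j-1}$ and $g_j$ be its left and right gates; for a cell $\{b\}$ both equal $b$. Put $m_j=\Pr[S_j\ne\emptyset]$ and $P_j=m_1+\dots+m_j$.

\smallskip\noindent\emph{Labels.}
Partition $[0,m_j)$ into subintervals, one for each non-empty value of $S_j$, of length equal to its probability. Arrange them lexicographically by the pair $(\min,\max)$ of the value. Let $S_j(u)$ be the value whose subinterval contains $u$, and let $S_j(u)=\emptyset$ for $u\in[m_j,1)$. We may regard the drawn sets as $S_j(u_i)$, for independent uniform labels $u_i$.

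Rearranging the subintervals lexicographically by $(\max,\min)$ defines a measure-preserving bijection $u\mapsto\hat u$ of $[0,m_j)$. Every set that precedes a singleton in the second arrangement also precedes it in the first. Hence
\begin{equation}\label{eq:multi}
 \hat u>u\quad\text{implies}\quad|S_j(u)|\ge2 .
\end{equation}

\smallskip\noindent\emph{The route.}
A visit to label $u$ in cell $j$ makes the deliveries $S_j(u)$. It has \emph{entry} $P_{j-1}+u$ and \emph{exit} $P_{j-1}+\hat u$. A stop at $g_j$ makes one delivery, and its entry and exit are both $P_j$. We build a sequence of stops, starting with a free stop at $g_0=0$, in which every entry is at most the previous exit plus~$1$. The set $S$ consists of the deliveries that lie in $T$.

The \emph{reach} after cell $j$ is the last exit so far, plus $1$, minus $P_j$. Initially the reach is $1$, which is admissible, and we keep it admissible. To process cell $j$, apply Lemma~\ref{lem:core} to $m=m_j$ and the current reach $r$. By property (a), the stops made respect the bound on entries. Let $\phi\le\frac32$ be the density of the visited label. The resulting reach $\hat r$ is given by the formula for $r'$, with $\hat u$ in place of $u$. Since $\hat u$ also has density at most $\frac32$, condition (A1) for $r'$ on $[0,1-m]$ implies
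\begin{equation}\label{eq:rhat}
 \Pr[\hat r\le s]\le\tfrac32s\qquad\text{for all } s\ge0 .
\end{equation}
Let $\sigma=\int_0^m(\frac32-\phi(u))(|S_j(u)|-1)\dd u$. For each $t$, the sets $\{u:\hat u\le t<u\}$ and $\{u:u\le t<\hat u\}$ have equal measure. So, by \eqref{eq:multi},
\[
 \Pr[\text{visit},\,\hat u\le t]-\Pr[\text{visit},\,u\le t]\le\int_{u\le t<\hat u}\big(\tfrac32-\phi(u)\big)\dd u\le\sigma .
\]
Thus $\Pr[\hat r\le s]\le\Pr[r'\le s]+\sigma$ for all $s$. We finish cell $j$ with a stop at $g_j$ on an event of probability $\min\{\sigma,1\}$ on which $\hat r$ is smallest, breaking ties at random. This stop raises the reach to $1$. The new reach stochastically dominates $r'$, so it is admissible.

The expected number of deliveries made while processing cell $j$ is at most
\[
 \tfrac32m+\int_0^m\phi(u)(|S_j(u)|-1)\dd u+\sigma=\tfrac32\,\E|S_j| ,
\]
which proves the first claim of the lemma.

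\smallskip\noindent\emph{Missed intervals.}
Let $I=[a,d]$. A non-empty set that misses $I$ lies before $I$, lies after $I$, or \emph{straddles} it, that is, has elements on both sides. Define
\[
 \alpha=\sum_j\Pr[S_j\neq\emptyset,\,\max S_j<a],\quad
 \gamma=\sum_j\Pr[S_j\ne\emptyset,\,\min S_j\le d],\quad
 e=\sum_j\Pr[S_j\text{ straddles } I].
\]
Then $\gamma-\alpha=\cov(I)+e$. If $e>0$, then $I$ lies inside one cell, and so $\gamma-\alpha\le1$. Whether or not $e>0$, it follows that
\begin{equation}\label{eq:deficit}
 e+(1+\alpha-\gamma)^+=(1-\cov(I))^+ .
\end{equation}
By the choice of the two arrangements, a stop that lies before $I$ has exit at most $\alpha$, and a stop that lies after $I$ has entry at least $\gamma$. Let $j$ be the first index with $g_j>d$. Then $\gamma\le P_j$, and no stop up to and including $g_{j-1}$ lies after $I$. If $S\cap I=\emptyset$, one of three events occurs.
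\begin{compactitem}
\item A visit straddles $I$. By (b), this has probability at most $\frac32e$.
\item Cell $j$ has a visit that lies after $I$. The preceding stop lies before $I$, so the entry of this visit is between $\gamma$ and $\min\{P_j,1+\alpha\}$. By (b), this has probability at most $\frac32(\min\{P_j,1+\alpha\}-\gamma)^+$.
\item All stops that precede $g_j$ lie before $I$. Then $\hat r\le1+\alpha-P_j$ in cell $j$. By \eqref{eq:rhat}, this has probability at most $\frac32(1+\alpha-P_j)^+$.
\end{compactitem}
By \eqref{eq:deficit}, the three bounds sum to $\frac32(1-\cov(I))^+$.
\end{proof}

\myparagraph{The approximation ratio.}
By \eqref{lp:marg}, each set $W$ drawn in Step~3 can be extended to a pair $(W,S_J)$ with distribution $\lambda_{J,\rho}/(1-\lambda^*_J)$, independently for all draws. The sets for the cells $\{b\}$ are drawn only in the analysis. The set $S$ of Lemma~\ref{lem:round} then consists of shipment times of the algorithm, so Step~4 does at least as well as $S$. By Lemmas~\ref{lem:cells} and~\ref{lem:round}, the expected cost of each retailer in \eqref{eq:cost} is at most $\frac32(1+4\eta)$ times its term in the linear program. In particular, intervals with infinite penalty are never missed. Together with \eqref{eq:ware}, this gives ratio $\frac32+6\eta$. Taking $k\ge6/\eps$ yields our main result.

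\begin{theorem}\label{thm:upper}
For every fixed $\eps>0$, JRP with arbitrary non-decreasing waiting costs has a randomized polynomial-time $(3/2+\eps)$-approximation algorithm.
\end{theorem}

\section{A Lower Bound of \texorpdfstring{$7/5$}{7/5} for JRP-D}

We use the following result of Khot, Kindler, Mossel and O'Donnell~\cite{kkmo}. Under the Unique Games Conjecture, for every $\delta>0$ there is an integer $M$ for which the following problem is NP-hard. Given a multiset $\mathcal E$ of equations $x_v+c\equiv x_u\pmod M$, each in two distinct variables, distinguish the case where some assignment satisfies at least a $1-\delta$ fraction of them from the case where none satisfies more than a $\delta$ fraction.

We call $u$ the \emph{head} and $v$ the \emph{tail} of the equation. We may assume that no variable is both a head and a tail. Indeed, splitting every variable into two copies does not decrease the optimum. It increases it by a factor of at most $4$, since each original variable can take the value of a random one of its copies.

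In our instance, each retailer needs a delivery in each of $L$ windows. It needs an extra delivery whenever its position within the window moves forward from one window to the next. A good assignment aligns the windows, so that no extra deliveries are needed. Without one, $k$ shipments per window will leave about $1/(2k)$ extra deliveries per window.

\myparagraph{Construction.}
Fix an integer $L\ge2$. Let $\delta=L^{-2}$, let $M$ be as above, and let $R=2^ML^4$. The \emph{layers} are the leaves of a complete $L$-ary tree of height $R$, ordered from left to right. For each layer and each equation we create a \emph{segment} of $(L+1)M$ consecutive times, with \emph{offsets} $0,\dots,(L+1)M-1$, followed by one \emph{separator} time. The segment \emph{belongs} to the tail of the equation. Segments are placed on the time line in the order of their layers. If $N$ is their number, we set $\COST=1/(LN)$.

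Given a head $u$ and a layer $i$, a \emph{random window for $(u,i)$} is obtained by three uniform choices: an equation $x_v+c\equiv x_u$ with head $u$; a segment of layer $i$ that belongs to $v$; and one of the $L$ offsets $s\in[0,LM)$ with $s\equiv-c\pmod M$. The window consists of the offsets $s,\dots,s+M-1$ of this segment, and offset $s+a$ has \emph{coordinate} $a$.

Now consider the following experiment. Let $u$ be the head of a uniformly random equation. Choose a uniform depth in $\{0,\dots,R-1\}$ and a uniform tree node $\tau$ of that depth. Independently for $j=1,\dots,L$, choose a uniform layer $i_j$ in the subtree of the $j$th child of $\tau$, and a random window $Q_j$ for $(u,i_j)$. Each outcome $\rho$ of the experiment is a retailer, with $\cost_\rho=4\Pr[\rho]/L$. Let $t_{j,a}$ be the time with coordinate $a$ in $Q_j$. The orders of $\rho$ have periods
\[
 Q_j\quad(1\le j\le L)\qquad\text{and}\qquad[\,t_{j,a}+1,\;t_{j+1,a}\,]\quad(1\le j<L,\;0\le a<M).
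\]
For fixed $L$ the instance has polynomial size.

The random depth prevents a schedule from gaining by a slow drift from layer to layer. Multi-scale constructions serve a similar purpose for ordering problems~\cite{cmm,ghmrc}, and the martingale argument below is a form of the local repetition lemma of~\cite{fkt}.

\begin{lemma}\label{lem:yes}
If some assignment satisfies at least a $1-\delta$ fraction of $\mathcal E$, then some schedule costs at most $5+6/L$.
\end{lemma}

\begin{proof}
Ship at all separators and, in each segment that belongs to $v$, at all offsets congruent to $x_v$. This costs $1+2/L$. A window drawn with the equation $x_v+c\equiv x_u$ contains one shipment, at coordinate $(x_v+c)\bmod M$. Each of the $L$ equations of a random retailer is uniform in $\mathcal E$, so all of them hold with probability at least $1-1/L$. In that case the $L$ shipments in its windows have the same coordinate, and they serve all its orders. Otherwise the retailer also uses the first separator after each window, for $2L$ deliveries in total. So the retailers pay at most $4(1+1/L)$.
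\end{proof}

\myparagraph{Winding numbers.}
For non-empty sets $X_1,\dots,X_L\subseteq\{0,\dots,M-1\}$, let $y_0=M-1$, and let $y_j$ be the largest element of $X_j+M\mathbb Z$ that is at most $y_{j-1}$. Define $\wind(X_1,\dots,X_L)=-\lfloor y_L/M\rfloor$. This is an integer between $0$ and $L$.

\begin{lemma}\label{lem:wind}
In a feasible schedule, let $X_j$ be the set of coordinates of the shipments in window $Q_j$ of a retailer. This retailer has at least $L+\wind(X_1,\dots,X_L)$ deliveries.
\end{lemma}

\begin{proof}
Let $a_j\le b_j$ be the coordinates of its first and last deliveries in $Q_j$. Let $A$ be the number of strict ascents in the sequence $a_1,b_1,\dots,a_L,b_L$. An ascent $a_j<b_j$ means a second delivery in $Q_j$. An ascent $b_j<a_{j+1}$ forces a delivery strictly between $Q_j$ and $Q_{j+1}$, because of the order with $a=b_j$. So there are at least $L+A$ deliveries.

At each ascent, subtract $M$ from all later terms. The sequence becomes non-increasing, and by induction $y_j$ is at least the shifted value of $b_j$. Hence $y_L\ge-AM$, that is, $\wind\le A$.
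\end{proof}

\begin{lemma}\label{lem:iid}
Let $X_1,\dots,X_L$ be independent copies of a non-empty random set $X$, and let $\theta=\max_a\Pr[a\in X]$. Then $\E\,\wind(X_1,\dots,X_L)\ge\frac L2\big(\E[1/|X|]-\theta\big)-1$.
\end{lemma}

\begin{proof}
The residues $z_j=y_j\bmod M$ form a finite Markov chain. Let $\pi$ be a stationary distribution. As $z_j\in X_j$, we have $\pi(a)\le\theta$ for all $a$. Start the walk from an independent $y_0\sim\pi$ instead of $M-1$. This lowers $y_0$, and hence $y_L$, by at most $M$, so it increases the winding number by at most $1$. The new winding number counts the steps with $z_j>z_{j-1}$, so its expectation is $L\Pr[z_1>z_0]$.

Let $F(a)=\sum_{b<a}\pi(b)$. The cyclic arc that runs from $z_1$ up to, but not including, $z_0$ has $\pi$-mass $F(z_0)-F(z_1)+\mathbf 1[z_1>z_0]$. By stationarity, its expected mass is $\Pr[z_1>z_0]$. Now condition on $X_1$. Its elements cut the cycle into $|X_1|$ arcs $B$, each starting at an element of $X_1$, and $z_1$ is the start of the arc that contains $z_0$. The conditional expected mass is therefore
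\[
 \frac12\sum_B\Big(\pi(B)^2-\sum_{a\in B}\pi(a)^2\Big)\ge\frac1{2|X_1|}-\frac\theta2 . \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:no}
If no assignment satisfies more than a $\delta$ fraction of $\mathcal E$, then every feasible schedule costs at least $7-24/L$.
\end{lemma}

\begin{proof}
Let $W$ be the set of shipment times, and let $\kappa=\COST|W|$. We may assume that $\kappa\le7$. For a head $u$ and a tree node $\tau$, let $D_{u,\tau}$ be the distribution of the set $X$ of coordinates of $W$ in a random window for $(u,i)$, where $i$ is a uniform layer in the subtree of $\tau$. Every such window is the period of an order, so $X\ne\emptyset$. Let $\theta_{u,\tau}=\max_a\Pr[a\in X]$. Below, $u$ and $\tau$ are distributed as in the experiment, and $X\sim D_{u,\tau}$.

First, the segment used to generate $X$ is uniform among all $N$ segments. Given this segment and the equation, the $L$ possible windows are disjoint. Hence $\E|X|\le|W|/(LN)=\kappa$.

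Second, we show that $\E\theta_{u,\tau}\le8/L$. Fix $\tau$. For a tail $v$ and a residue $b$, count the shipments with offset congruent to $b$ in a segment, and average this count over the segments that belong to $v$ in the subtree of $\tau$. Let $n_v(b)$ be this average divided by $L$, and let $n_v=\sum_bn_v(b)>0$. Given that the window uses the equation $x_v+c\equiv x_u$,
\[
 \Pr[a\in X]\le\min\{1,n_v(a-c)\}\le\frac{n_v}L+L\cdot\frac{n_v(a-c)}{n_v},
\]
as can be seen by treating $n_v\ge L$ and $n_v<L$ separately. Assign to each head $u$ a value $a_u$ that attains $\theta_{u,\tau}$, and to each tail $v$ the value $b$ with probability $n_v(b)/n_v$. The expected fraction of satisfied equations is the average of $n_v(a_u-c)/n_v$ over $\mathcal E$, so this average is at most $\delta$. The average of $n_v$ over $\mathcal E$ and $\tau$ is at most $\kappa$. Thus $\E\theta_{u,\tau}\le\kappa/L+L\delta\le8/L$.

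Third, fix $u$ and follow a uniformly random path from the root to a leaf. Along it, the probability vectors $D_{u,\tau}$ form a martingale whose Euclidean norm is at most $1$. Its $R$ increments are orthogonal, so $\E\|D_{u,\tau'}-D_{u,\tau}\|_2^2\le1/R$, where $\tau'$ is a uniform child of the random node $\tau$. By Cauchy--Schwarz,
\[
 \E\|D_{u,\tau'}-D_{u,\tau}\|_1\le\sqrt{2^M/R}=L^{-2}.
\]
Given $u$ and $\tau$, the sets $X_1,\dots,X_L$ of a random retailer are independent, and their distributions are those of the children of $\tau$. Replacing them by independent samples from $D_{u,\tau}$ changes their joint distribution by at most $1/L$ in total variation, on average over $u$ and $\tau$. It therefore changes the expected winding number by at most $1$.

By Lemma~\ref{lem:iid}, a random retailer thus has $\E\,\wind\ge\frac L2\E[1/|X|]-6$. By Lemma~\ref{lem:wind}, the schedule costs at least
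\[
 \kappa+\frac4L\big(L+\E\,\wind\big)\ge4+\E\Big[|X|+\frac2{|X|}\Big]-\frac{24}L\ge7-\frac{24}L,
\]
because $k+2/k\ge3$ for every positive integer $k$.
\end{proof}

Letting $L$ grow in Lemmas~\ref{lem:yes} and~\ref{lem:no}, we arrive at the following.

\begin{theorem}\label{thm:lower}
Assume the Unique Games Conjecture. For every $\eps>0$, it is NP-hard to approximate JRP-D, and hence JRP, within a factor of $7/5-\eps$.
\end{theorem}

\section{Final Comments}

The main open question is whether $7/5$ is the true threshold, for JRP or at least for JRP-D. The last step in the proof of Lemma~\ref{lem:no} is tight for one or two shipments per window, and Lemma~\ref{lem:iid} favors evenly spaced shipments. Our algorithm also uses one or two local schedules, but it draws them independently. We do not know how to correlate the two draws so that they are evenly spaced for all retailers at once.

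Our reduction relies on deadlines, so it gives no lower bound for linear waiting costs. Our upper bound is relative to a linear program of size $n^{O(1/\eps^2)}$ per retailer, so it does not bound the integrality gap of the natural relaxation used in~\cite{lrss,source}.

\appendix

\section{Three Inequalities for Long Cells}\label{app}

We repeatedly use the bound $az-bz^2\le a^2/(4b)$, valid for $b>0$.

\myparagraph{Inequality \eqref{eq:E1}.}
For $r\le\frac12$ the term $\Gamma$ vanishes, and
\[
 \omega(r)-\tfrac r2\le\tfrac r2-\tfrac23r^2\le\tfrac3{32}<\tfrac13-\tfrac7{32}.
\]
For $r=\frac12+z$ with $0\le z\le\frac12$, we have $\omega(r)-\frac13=\frac38z-\frac12z^2+\frac16z^3\le\frac38z-\frac5{12}z^2$. Also $\Gamma(z)\le\frac32\int_0^z(\frac13-s)^+\dd s\le\frac z4+\frac1{48}$. So the left side is at most
\[
 \tfrac z2+\big(\tfrac z8-\tfrac5{12}z^2\big)+\tfrac1{48}\le\tfrac z2+\tfrac3{320}+\tfrac1{48}<\tfrac z2+\tfrac1{32},
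\]
and the last expression is the right side.

\myparagraph{Inequality \eqref{eq:E2}.}
Let $D(r)$ be the left side minus $\frac38r$. We must show that $D(r)\le-\frac{21}{128}$. For $r\le\frac23$ we have $\Lambda(r)=\frac5{12}-\omega(r+\frac13)$, which gives
\[
 D(r)=-\tfrac{14}{81}+\big(\tfrac5{72}r-\tfrac16r^2\big)+\Gamma(r-\tfrac58).
\]
If $r\le\frac58$, this is at most $-\frac{14}{81}+\frac{25}{3456}<-0.165<-\frac{21}{128}$. If $\frac58\le r\le\frac23$, the bracket is at most $-\frac{25}{1152}$, while $\Gamma(r-\frac58)\le\frac12\cdot\frac1{24}=\frac{24}{1152}$. So $D(r)<-\frac{14}{81}$.

For $r\ge\frac23$ we have $\Lambda(r)=0$. With $z=r-\frac58$,
\[
 D(r)=-\tfrac{599}{3072}-\tfrac{15}{128}z-\tfrac7{16}z^2+\tfrac16z^3+\Gamma(z).
\]
For $\frac13\le z\le\frac38$, $\Gamma$ is constant and $D$ decreases, so it suffices to consider $z\le\frac13$. There $\Gamma(z)=\frac12z-\frac{11}{12}z^2+\frac13z^3$, and
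\[
 D(r)+\tfrac{599}{3072}=\tfrac{49}{128}z-\tfrac{65}{48}z^2+\tfrac12z^3\le\tfrac{49}{128}z-\tfrac{19}{16}z^2\le\tfrac{2401}{77824}<\tfrac{95}{3072}.
\]
Hence $D(r)<-\frac{504}{3072}=-\frac{21}{128}$.

\myparagraph{Inequality \eqref{eq:E3}.}
For $r\le m$ the integral vanishes and $1-m\ge\frac{36}{96}$. So we need $\frac34r^2-\frac16r^3-\frac16r\ge-\frac1{96}$. For $r\le\frac14$ the left side is at least $\frac{17}{24}r^2-\frac16r\ge-\frac1{102}$. For $r\ge\frac14$ it is positive, because $\frac34r-\frac16r^2\ge\frac{17}{96}>\frac16$.

For $r=m+z$ with $0\le z\le\frac12$, the integral equals $\frac32z-\frac54z^2+\frac13z^3\le\frac32z-\frac{13}{12}z^2$. Since $\omega(r)\le\frac5{12}$ and $r\le\frac58+z$, the left side of \eqref{eq:E3} minus $\frac r6$ is at least
\[
 \tfrac{23}{48}-\tfrac23z+\tfrac{13}{12}z^2\ge\tfrac{23}{48}-\tfrac4{39}>\tfrac{35}{96}.
\]

\end{document}
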